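# The half-wave maps equation with distinct limits at infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the half-wave maps equation $\partial_tu=u\times|D|u$, $u:\mathbb R\times\mathbb R\to\mathbb S^2$, for data of infinite energy, and we solve its Riemann problem. For a datum joining two distinct points of the sphere, we compute the asymptotics of $u(t,\xi t)$ for all $\xi$ outside a countable set. The solution converges to an explicit profile except on two bands of velocities, where it is a modulated periodic wave whose phase grows like $\log t$. The proof rests on global existence, uniqueness and an explicit formula for all data of Hölder regularity $s>1/2$, with no condition at infinity.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Explicit formula and well-posedness. 4. Long time behavior of domain walls.

## 1 Introduction

This paper concerns the half-wave maps equation
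$$\partial_tu=u\times|D|u,\qquad (t,x)\in\mathbb R\times\mathbb R,\qquad u(t,x)\in\mathbb S^2. \tag{1.1}$$
Using the Pauli matrices, we identify $u$ with the Hermitian matrix $U=u\cdot\sigma$. Then $U^2=I$ and (1.1) reads $\partial_tU=-\frac i2[U,|D|U]$.

The equation was obtained as a continuum limit of Haldane–Shastry spin chains by Zhou and Stone [19] and by Lenzmann and Schikorra [13], who also classified its finite energy traveling waves. Gérard and Lenzmann found a Lax pair [8], and Liu constructed global weak solutions [14]. Adapting Gérard's formula for the Benjamin–Ono equation [7], Gérard and Lenzmann derived an explicit formula for (1.1). They proved global existence for rational data, and soliton resolution when the discrete spectrum is simple [9]. They later proved global well-posedness in $H^{1/2}(\mathbb T)$ and announced the analogous result on the line [10]. A recent preprint of Tang and Tian [17] treats well-posedness and soliton resolution in the energy space on the line.

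All these works require finite energy. This excludes every *domain wall*, by which we mean a Lipschitz map $u_0:\mathbb R\to\mathbb S^2$ such that
$$|u_0'(x)|\le C\langle x\rangle^{-1-\epsilon}\ \text{ for some }\epsilon>0,\qquad u_+:=u_0(+\infty)\ne u_-:=u_0(-\infty). \tag{1.2}$$
Describing the evolution of such data is the Riemann problem. It goes back to Gurevich and Pitaevskii for KdV [11], and was studied for the Landau–Lifshitz magnet in [5]. For (1.1), we know of no earlier work on it, even for global existence.

Our starting point is an idea of Chen [2] for the defocusing Calogero–Moser derivative NLS on a nonzero background. He rearranged the explicit formula so that the resolvent acts only on a difference quotient $(f(x)-f(z))/(x-z)$, which is square integrable although $f$ is not. We apply this to (1.1), where the holomorphic part of a domain wall is not even bounded. We then continue the formula to real $z$, where it becomes a matrix factorization that determines $u(t,x)$ pointwise.

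We write $\mathcal C^s=B^s_{\infty,\infty}(\mathbb R)$ for the Hölder–Zygmund spaces. For $s>1/2$, the product $u\times|D|u$ is a well defined distribution when $u\in\mathcal C^s$. We denote by $\Pi$ the projector onto the space $L^2_+$ of functions with nonnegative frequencies, and we set
$$\Pi_-=I-\Pi,\qquad T_Uf=\Pi(Uf),\qquad D_zf=\Pi\Big(\frac f{x-z}\Big)\quad(z\in\mathbb C_+).$$
The operator $T_U$ is the Lax operator of [9]. On $L^2_+$, $D_z$ is the difference quotient.

### 1.1 Main results

We begin with the Cauchy problem.

**Theorem 1.1.** *Let $s>1/2$ and $u_0\in\mathcal C^s(\mathbb R;\mathbb S^2)$. Then (1.1) has a unique $\mathbb S^2$-valued solution $u\in C(\mathbb R;L^\infty)\cap L^\infty_{\rm loc}(\mathbb R;\mathcal C^s)$ with $u(0)=u_0$. For $|t|\le L$ and data of norm at most $L$,*
$$\|u(t)\|_{\mathcal C^s}\le C_{s,L},\qquad \|u(t)-\tilde u(t)\|_{L^\infty}\le C_{s,L}\|u_0-\tilde u_0\|_{\mathcal C^s}.$$

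By interpolation, the flow is continuous with values in $\mathcal C^{s'}$ for $s'<s$. The solution is given by the following analogue of Chen's formula.

**Theorem 1.2.** *For $t\in\mathbb R$ and $z\in\mathbb C_+$, the equation $F+tD_zT_{U_0}F=D_zU_0$ has a unique matrix-valued solution $F\in L^2_+$. The Poisson extension of $U(t)$ is*
$$U(t,z)=U_0(z)-t\big[(T_{U_0}F)(z)+(T_{U_0}F)(z)^*\big]. \tag{1.3}$$

We now state our principal result. The symmetries $u(t,-x)$ and $-u(-t,x)$ allow us to consider only $x\ge0$ and $t\to+\infty$. After a rotation of the sphere,
$$u_+=(0,0,1),\quad u_-=u_+-2b\,\mathbf m,\quad \mathbf m=(a,0,b),\quad a\ge0,\quad b>0,\quad a^2+b^2=1.$$
Let $r(\xi)=\sqrt{\xi^2-a^2}$, with $r\in i\mathbb R_+$ for $|\xi|<a$. Set
$$\mu(\xi)=\frac1{2r}\log\frac{b+r}{b-r}\quad(|\xi|<1),\qquad \mu(\xi)=\frac1{2r}\log\frac{r+b}{r-b}\quad(|\xi|>1),\qquad \phi(\xi)=\frac1\pi\int_\xi^\infty\mu .$$
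The function $\mu$ is positive, even, integrable, and analytic away from $\pm1$. Let $\mathcal R_\xi$ be the rotation with axis $\mathbf m$ and angle $-2\phi(\xi)$. For $0\le\xi<1$, $\xi\neq a$, and $\zeta\in\mathbb C$, put
$$\lambda=\sqrt{1-\xi^2},\qquad q=\frac{a\lambda}{b\xi+r},\qquad \nu=\frac{r\mu}\pi,\qquad Q_\xi(\zeta)=\mathcal R_\xi(\lambda\operatorname{Re}\zeta,\,-\lambda\operatorname{Im}\zeta,\,\xi).$$
Then $|q|=1$ for $\xi<a$, and $0\le q<1$ for $a<\xi<1$. Let $\mathcal E$ consist of $a$, $1$ and the nonnegative eigenvalues of $T_{U_0}$.

**Theorem 1.3.** *Let $u_0$ satisfy (1.2). The set $\mathcal E$ can accumulate only at $a$ and $1$. As $t\to+\infty$, locally uniformly for $\xi\in[0,\infty)\setminus\mathcal E$:*

1. *If $\xi>1$, then $u(t,\xi t)\to\mathcal R_\xi u_+$.*
2. *If $\xi<a$, then $u(t,\xi t)\to Q_\xi(-q)$.*
3. *If $a<\xi<1$, then*
$$u(t,\xi t)=Q_\xi\Big(\frac{e^{i\theta}-q}{1-qe^{i\theta}}\Big)+o(1),\qquad \theta=\frac{\log t}{\pi}\log\frac{b+r}{b-r}+\delta(\xi).$$

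*The phase $\delta:(a,1)\setminus\mathcal E\to\mathbb R/2\pi\mathbb Z$ is continuous. It is determined by the generalized eigenfunctions of $T_{U_0}$, as in Lemma 4.2.*

There is no smallness or genericity assumption, and the shape of the wall enters only through $\delta$ and $\mathcal E$. For an antipodal wall we have $a=q=0$. The wall then melts into a spiral, with $u_3(t,\xi t)\to\xi$ for $0<\xi<1$, $\xi\notin\mathcal E$.

The theorem also shows that the problem with a pure step is ill posed.

**Corollary 1.4.** *Let $u_0$ satisfy (1.2), let $u_\varepsilon$ be the solution with datum $u_0(x/\varepsilon)$, and fix $t>0$. As $\varepsilon\to0$, $u_\varepsilon(t,\xi t)$ converges weakly-$*$ on $a<\xi<1$ to $Q_\xi(-q)$, whose squared length is $1-\lambda^2(1-q^2)<1$. In particular, no subsequence converges in measure on any subinterval.*

Several tools below come from elsewhere. The identity $T_U^2=I-H_U^*H_U$ is from [9], where real eigenvalues of the operator in the explicit formula were excluded for rational data. Lemma 2.4 is a vanishing lemma in the sense of Riemann–Hilbert theory [20], and Section 3.2 is a dressing argument [18]. Section 3.3 uses the commutator method of [3]. Section 4.1 uses the commutative factorization of Khrapkov and Daniele [12, 4].

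## 2 Preliminaries

### 2.1 Hardy classes

Let $\mathcal H_\pm$ be the set of functions that belong to $\langle x\rangle^kL^1$ for some $k$ and have Fourier support in $\pm[0,\infty)$. Up to a factor $(x\pm i)^k$, these are elements of the Hardy space $H^1(\mathbb C_\pm)$, and we identify them with their holomorphic extensions. We use the following classical facts [6].

- Conjugation exchanges $\mathcal H_+$ and $\mathcal H_-$, and $\mathcal H_+\cap\mathcal H_-$ consists of the polynomials.
- A product of two elements of $\mathcal H_+$ lies in $\mathcal H_+$ if it lies in some $\langle x\rangle^kL^1$.
- A nonzero element of $\mathcal H_\pm$ does not vanish on a set of positive measure.
- $\Pi$ is bounded on $L^p$ for $1<p<\infty$, and on $L^{2,\alpha}:=L^2(|x|^{2\alpha}dx)$ for $|\alpha|<1/2$.

**Lemma 2.1.** *Let $\chi\in C_c^\infty$, and let $f_n\in\mathcal H_\pm$ be bounded in $\langle x\rangle^kL^1$. Then $\Pi_\mp(\chi f_n)$ is precompact in every Sobolev space $H^m$, where $\Pi_+=\Pi$.*

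*Proof.* Take the upper sign. Let $\vartheta$ be smooth, equal to $1$ on $[-1,\infty)$ and to $0$ on $(-\infty,-2]$. Then $\widehat{\chi f_n}(\kappa)$ is the pairing of $f_n$ with $\vartheta(D)(\bar\chi e^{i\kappa x})$. This test function tends to zero in the Schwartz space, faster than any power of $|\kappa|$, as $\kappa\to-\infty$. So the functions $\widehat{\chi f_n}$ are equicontinuous and decay rapidly on $\kappa\le0$, uniformly in $n$. ∎

### 2.2 The Lax operator and the difference quotient

Fix $1/2<s'<s$ and let $Y=L^2_+\cap\mathcal C^s$. Put $H_Uf=\Pi_-(Uf)$ and $K_Uf=\Pi(UH_Uf)$. We denote Littlewood–Paley projectors by $P_N$, with $N\ge1$ dyadic.

**Lemma 2.2.** *For $U\in\mathcal C^s$, the operators*
$$T_U:Y\to Y,\qquad \Pi_\mp U\Pi_\pm:L^2\to H^{s'}\subset L^\infty,\qquad K_U:L^2_+\to Y$$
*are bounded. Their norms are at most $C\|U\|_{\mathcal C^s}$ for the first two and $C\|U\|_{\mathcal C^s}^2$ for the last.*

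*Proof.* The first claim holds because $\Pi$ is bounded on $L^2\cap\mathcal C^s$. For large $N$, only frequencies $\gtrsim N$ of $U$ contribute to $P_N\Pi_\mp U\Pi_\pm f$. Hence
$$\|P_N\Pi_\mp U\Pi_\pm f\|_{L^p}\lesssim N^{-s}\|U\|_{\mathcal C^s}\|\Pi_\pm f\|_{L^p},\qquad p=2,\infty.$$
The case $p=2$ gives the second claim. The case $p=\infty$, applied to $H_Uf$, gives the third. Low frequencies are controlled by the $L^2$ norm. ∎

For $h\in Y$ and $z\in\overline{\mathbb C_+}$, let $D_zh=(h(x)-h(z))/(x-z)$. Write $\eta=\operatorname{Im}z$ and
$$\omega_j(\eta)=1+\sum_{N\le1/\eta}N^{j+1/2-s}.$$
Then $\omega_0$ is bounded and $\omega_i\omega_j\lesssim\omega_{i+j}$.

**Lemma 2.3.** *For $\eta>0$,*
$$\|\partial_z^jD_zh\|_{L^2}+|h^{(j)}(z)|\le C_j\,\omega_j(\eta)\|h\|_Y. \tag{2.1}$$
*Moreover, if $h_n\rightharpoonup h$ in $L^2$, $h_n$ is bounded in $Y$, and $z_n\to z$ in $\overline{\mathbb C_+}$, then $h_n(z_n)\to h(z)$ and $D_{z_n}h_n\to D_zh$ in $L^2_+$.*

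*Proof.* Let $\|h\|_Y=1$. Taylor's formula and Bernstein's inequality give
$$|\partial_z^jD_zP_Nh(x)|\lesssim N^{j+1-s}\langle N|x-z|\rangle^{-1},$$
whose $L^2$ norm is $O(N^{j+1/2-s})$. We sum this over $N\le1/\eta$. The remaining part $\tilde h$ of $h$ satisfies $\|\tilde h\|_\infty\lesssim\min(1,\eta^s)$ and
$$\|\partial_z^jD_z\tilde h\|_2=j!\,\|\Pi((x-z)^{-j-1}\tilde h)\|_2\lesssim\eta^{-j-1/2}\|\tilde h\|_\infty.$$
The same splitting bounds $h^{(j)}(z)$.

For the last claim, take $s'<1$. The $h_n$ are uniformly bounded and Hölder on $\overline{\mathbb C_+}$, so they converge locally uniformly. Also $|D_{z_n}h_n|\lesssim\min(|x-z_n|^{s'-1},|x-z_n|^{-1})$. Vitali's theorem applies. ∎

Since $\omega_1(\eta)\lesssim\eta^{-\kappa}$ near $0$ for some $\kappa<1$, both operators in (2.1) with $j=0$ are Hölder continuous in $z$ up to the real axis.

For Hermitian $U\in\mathcal C^s$, we replace the undefined function $\Pi U$ by
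$$\mathcal U(z)=\frac1{2\pi i}\int\Big(\frac1{x-z}-\frac x{1+x^2}\Big)U(x)\,dx.$$
Then $\mathcal U\in\mathcal H_+$, $\mathcal U+\mathcal U^*=U$, and $\mathcal U(x)=O(\log(2+|x|))$. With $g_0=\Pi(U/(x-i))\in Y$,
$$\mathcal U=\mathcal U(i)+(x-i)g_0,\qquad D_z\mathcal U=g_0+(z-i)D_zg_0. \tag{2.2}$$
Thus Lemma 2.3 also applies to $\mathcal U$, for bounded $z$. For $z\in\mathbb C_+$ we have $D_z\mathcal U=D_zU$.

### 2.3 The resolvent equation

Let $t\in\mathbb R$, $z\in\overline{\mathbb C_+}$ and $\Gamma=x-z+tU(x)$. Given $g\in L^2_+$, we look for $(F,c)\in L^2_+\times\mathbb C^2$ such that
$$(x-z)F+tT_UF+c=g. \tag{2.3}$$
Equivalently, $\Gamma F=g-c+tH_UF$. A polynomial in $\langle x\rangle L^2$ is constant, so (2.3) holds for some $c$ exactly when $\Gamma F-g\in\mathcal H_-$.

**Lemma 2.4.** *Let $U\in L^\infty$ be Hermitian. A solution of (2.3) with $\eta>0$ satisfies $|c|\le C\eta^{-1/2}\|g\|_2$. If $g=0$ and $\eta\ge0$, then $(F,c)=0$.*

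*Proof.* The Fourier transform of $xF+c$ is $i\hat F'$ on $(0,\infty)$, and $\hat F(0^+)=2\pi ic$. Pairing (2.3) with $F$ gives
$$\pi|c|^2+\eta\|F\|_2^2=-\operatorname{Im}(g,F)_{L^2}.$$
This settles the case $\eta>0$.

Let $\eta=0$ and $g=0$. The function $x\mapsto\langle\Gamma F,F\rangle_{\mathbb C^2}$ is real and belongs to $\mathcal H_-$, so it is a polynomial. It lies in $L^1+L^2$, so it vanishes. Since $\Gamma$ is positive definite for large $x$, $F$ vanishes on a half-line. Hence $F=0$ and $c=0$. ∎

The next proposition uses the constraint $U^2=I$.

**Proposition 2.5.** *Let $u\in\mathcal C^s(\mathbb R;\mathbb S^2)$ and $g\in Y$. Then (2.3) is equivalent to*
$$F=\tfrac12\sum_\pm D_{z\mp t}h_\pm,\qquad c=\tfrac12\sum_\pm h_\pm(z\mp t),\qquad h_\pm=g\pm(T_Ug-\mathcal Uc+tK_UF). \tag{2.4}$$
*Write this system as $(I-\mathcal K)(F,c)=\mathcal Ag$. Then $I-\mathcal K$ is invertible on $L^2_+\times\mathbb C^2$, with a bound depending only on $s$ and on upper bounds for $|t|$, $|z|$, $\|U\|_{\mathcal C^s}$.*

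*Moreover, suppose that $t_n$ and $z_n$ converge, $U_n$ is bounded in $\mathcal C^s$ and converges locally uniformly, and $g_n$ is bounded in $Y$ and converges weakly. Then the solutions converge strongly.*

*Proof.* We omit the index $U$. Suppose (2.3) holds with $g\in L^2_+$. Multiply $\Gamma F=g-c+tHF$ by $U$, use $U^2=I$, and separate the terms in $\mathcal H_+$ from those in $\mathcal H_-$. We obtain, for some constant $c'$,
$$(x-z)TF+tF=Tg-\mathcal Uc+tKF+c'. \tag{2.5}$$
Adding and subtracting (2.3) and (2.5) gives
$$(x-z\pm t)(F\pm TF)=h_\pm-c\pm c'.$$
When $g\in Y$, the right side is continuous. Since $F\pm TF\in L^2_+$, it must vanish at $z\mp t$. This yields (2.4).

Conversely, assume (2.4) and put $F^\sharp=\frac12\sum_\pm\pm D_{z\mp t}h_\pm$. Then
$$(x-z)F+tF^\sharp+c=g,\qquad (x-z)F^\sharp+tF=Tg-\mathcal Uc+tKF+\text{const}.$$
With $d=TF-F^\sharp$, the first identity says that $(F,c)$ solves (2.3) with right side $g+td$. Subtract the second identity from the corresponding equation (2.5). We find that $(x-z)d-tTd$ is constant. Lemma 2.4, applied with $-t$, gives $d=0$. So (2.3) holds.

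By Lemmas 2.2 and 2.3, $\mathcal K$ is compact. By Lemma 2.4, $I-\mathcal K$ is injective. Hence it is invertible.

Now let the parameters converge as in the statement, and let $(F_n,c_n)\rightharpoonup(F,c)$. Then $K_{U_n}F_n\rightharpoonup K_UF$, with a bound in $Y$. By Lemma 2.3 and (2.2),
$$\mathcal K_n(F_n,c_n)\to\mathcal K(F,c),\qquad \mathcal A_ng_n\to\mathcal Ag\qquad\text{strongly}.$$
If the uniform bound failed, we could find unit vectors with $(I-\mathcal K_n)(F_n,c_n)\to0$, and convergent parameters by Ascoli's theorem. A subsequence would converge strongly to a nonzero element of $\ker(I-\mathcal K)$, which is impossible. The last assertion follows from the same convergences. ∎

## 3 Explicit formula and well-posedness

### 3.1 Construction of the solution

Let $U=U_0$ be as in Theorem 1.1. We seek matrices $F(t,z)\in L^2_+$ and $\mathcal W(t,z)\in\mathbb C^{2\times2}$ with
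$$(x-z)F+tT_UF+\mathcal W=\mathcal U. \tag{3.1}$$
Following the idea of [2], we subtract the difference quotient $g_0$. By (2.2), the pair $(F-g_0,\mathcal W-\mathcal U(i))$ must solve (2.3), column by column, with $g=(z-i)g_0-tT_Ug_0\in Y$. So (3.1) has a unique solution for every $z\in\overline{\mathbb C_+}$.

For $\eta>0$, (3.1) is equivalent to
$$F+tD_zT_UF=D_zU,\qquad \mathcal W=\mathcal U(z)-t(T_UF)(z).$$
Hence $W:=\mathcal W+\mathcal W^*$ is the right side of (1.3). It commutes with translations of $U$.

**Proposition 3.1.** *$W(t,\cdot)$ is the Poisson integral of its boundary values. These belong to $C(\mathbb R;L^\infty)$, equal $U_0$ at $t=0$, and satisfy both estimates of Theorem 1.1.*

*Proof.* By translation invariance it suffices to make estimates at $\operatorname{Re}z=0$. For $\eta\ge2|t|+1$, a Neumann series gives $\|F\|_2\lesssim\eta^{-1/2}$, so $W$ is bounded there. For the remaining $\eta$ we use Proposition 2.5. Thus $W$ is bounded and harmonic.

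The operators in (2.4) are uniformly continuous in $(t,z)$ on bounded sets, and polynomial in $U\in\mathcal C^s$. This gives the continuity statements and the Lipschitz estimate.

These operators are also holomorphic in $z$, with $j$-th derivatives $O(\omega_j)$. Since $\omega_i\omega_j\lesssim\omega_{i+j}$, Leibniz' rule gives $\|\partial_z^jF\|_2\lesssim\omega_j(\eta)$. Take an integer $k>s+1/2$. The pair $(\partial_z^kF,\partial_z^k\mathcal W)$ solves (2.3) with $g=k\,\partial_z^{k-1}F$. By Lemma 2.4,
$$|\partial_z^k\mathcal W|\lesssim\eta^{-1/2}\omega_{k-1}(\eta)\lesssim\eta^{s-k},\qquad 0<\eta\le1.$$
This is the characterization of $\mathcal C^s$ by Poisson integrals [16, Ch. V]. ∎

The following factorization is our main tool.

**Proposition 3.2.** *Let $z=y\in\mathbb R$ and $\Phi=I-tF$. Then $\Gamma\Phi$ is locally bounded and belongs to $\mathcal H_-$, and*
$$\Phi^*\,(x-y+tU_0(x))\,\Phi=x-y+tW(t,y)\qquad\text{for a.e. }x. \tag{3.2}$$
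*Moreover, $W(t,y)=w\cdot\sigma$ for some $w\in\mathbb S^2$.*

*Proof.* By (3.1),
$$\Psi:=\Gamma\Phi=x-y+t\,\mathcal U^*+t\,\mathcal W-t^2H_UF\in\mathcal H_-,$$
and this is locally bounded by Lemma 2.2. The matrix $\Phi^*\Psi$ is Hermitian and lies in $\mathcal H_-$, so it is a polynomial. Using $(x-y)F^*=\mathcal U^*-\mathcal W^*-t(T_UF)^*$, we get
$$\Phi^*\Psi-(x-y+tW)=t^2\big[(T_UF)^*-H_UF-F^*(\mathcal U^*+\mathcal W-tH_UF)\big].$$
The right side is in $\log(2+|x|)L^2$, so this polynomial vanishes.

For $t\ne0$, take determinants in (3.2). The monic quadratic polynomial $\det(x-y+tW)$ equals $|\det\Phi|^2((x-y)^2-t^2)$, so it changes sign at $y\pm t$. Hence $W$ has eigenvalues $\pm1$. ∎

### 3.2 Existence

Assume first that $U_0\in\mathcal C^s$ for all $s$. By (2.1), $(F,\mathcal W)$ is then smooth in $(t,z)$ up to the real axis, with values in $L^2_+\times\mathbb C^{2\times2}$.

The vector field $\mathcal L=t\partial_t-(x-y)\partial_y$ satisfies $\mathcal L\Gamma=\Gamma$. Differentiating (3.1) in $y$, we find
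$$\Xi:=\mathcal L\Phi+t\Phi\mathcal W_y=-t^2(F_t+T_UF_y+F\mathcal W_y)\in L^2_+.$$
Also $\Gamma\Xi=\mathcal L\Psi-\Psi+t\Psi\mathcal W_y\in\mathcal H_-$. By Lemma 2.4, $\Xi=0$.

Let $R=x-y+tW$. Applying $\mathcal L$ to (3.2) gives $\mathcal LR=R-t\mathcal W_y^*R-tR\mathcal W_y$, that is,
$$W_t=-\mathcal W_y^*W-W\mathcal W_y.$$
Since $|D|W=-\partial_\eta W$ at $\eta=0$, we have $\mathcal W_y=\frac12(W_y+i|D|W)$. As $W^2=I$, we conclude that $W_t=-\frac i2[W,|D|W]$.

A general datum is the limit in $\mathcal C^{s'}$ of the smooth data $P_{\le N}u_0/|P_{\le N}u_0|$. By Proposition 3.1 and interpolation, the corresponding solutions converge to $W$ in $\mathcal C^{s''}$ for $1/2<s''<s'$, locally uniformly in time. So $W$ solves (1.1).

### 3.3 Uniqueness

Let $u,\tilde u$ be two solutions with all derivatives bounded, and put $e=(u-\tilde u)/(x+i)$. Since $[|D|,x]=-i\operatorname{sgn}D$,
$$\partial_te=u\times|D|e-\frac i{x+i}\,u\times(\operatorname{sgn}D)e+e\times|D|\tilde u.$$
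The matrix $u\times$ is antisymmetric, and its commutator with $|D|$ is bounded on $L^2$ [1]. Thus $\big|\frac d{dt}\|e\|_2^2\big|\le C\|e\|_2^2$. Smooth solutions are therefore unique, and their flow is a group.

Fix $T>0$ and $z$ with $\eta>4T$. Let $\mathcal F(t,U_0)$ be the right side of (1.3). By the Neumann series, $\mathcal F$ is $C^1$ with bounded derivatives on $\{|t|\le T,\ \|U_0\|_\infty<2\}$. Differentiating the group law gives, for smooth sphere-valued $U$,
$$\partial_t\mathcal F(t,U)=d_U\mathcal F(t,U)\big[-\tfrac i2[U,|D|U]\big]. \tag{3.3}$$

Now let $u$ be any solution in the class of Theorem 1.1. We may assume $s<1$. Put $v_N=P_{\le N}u$. Then
$$\|P_{\le N}(u\times|D|u)-v_N\times|D|v_N\|_\infty\lesssim N^{1-2s},\qquad \|1-|v_N|^2\|_\infty\lesssim N^{-2s}.$$
For the first estimate, split $|D|u$ at frequency $8N$. The low part has size $N^{1-s}$, and commuting $u$ with $P_{\le N}$ gains $N^{-s}$. The high part contributes $\sum_{M\gtrsim N}M^{1-2s}$. The second estimate is the usual bound for $P_{\le N}|u|^2-|P_{\le N}u|^2$.

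Set $u_N=v_N/|v_N|$ and choose $1<\alpha<2s$. Bernstein's inequality gives $\|u_N-v_N\|_{\mathcal C^\alpha}\lesssim N^{\alpha-2s}$. Since $v_N\times|D|v_N$ is orthogonal to $v_N$,
$$\partial_tu_N=u_N\times|D|u_N+O_{L^\infty}(N^{\alpha-2s}).$$
By (3.3), $\frac d{d\tau}\mathcal F(t-\tau,U_N(\tau))=O(N^{\alpha-2s})$. Integrating and letting $N\to\infty$ gives $U(t,z)=\mathcal F(t,U_0)$ for $|t|\le T$ and $\eta>4T$. These values determine $U(t)$. Theorems 1.1 and 1.2 are proved. ∎

## 4 Long time behavior of domain walls

Assume (1.2), with $\epsilon\le1/2$, and take $s=3/4$. Let $V^0=U_\pm$ for $\pm x>0$, and $\Delta=U_0-V^0$. Then $|\Delta|\lesssim\langle x\rangle^{-\epsilon}$. Throughout this section,
$$w=x-\xi,\qquad \Gamma^0=w+V^0.$$

### 4.1 The step

Put $\Sigma=\mathbf m\cdot\sigma$ and
$$E(w)=\begin{pmatrix}bw&a(w-1)\\a(w+1)&-bw\end{pmatrix}.$$
Direct computation gives $E^2=w^2-a^2$, $E^T\Sigma=\Sigma E$, and $w+U_\pm=\Sigma(E\pm b)$. By the definition of $\mu$,
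$$(w+U_-)\,e^{2\mu(w)E}=\operatorname{sgn}(w^2-1)\,(w+U_+). \tag{4.1}$$
For $w\in\mathbb C_+$, define
$$\gamma(w)=\frac1{\pi i}\int_{-\infty}^{-\xi}\frac{\mu(w')}{w'-w}\,dw'.$$
On the real axis, $\operatorname{Re}\gamma=\mu(w)\mathbf 1_{x<0}$. Therefore
$$(e^{\gamma E})^*\,\Gamma^0e^{\gamma E}=\Gamma^0e^{2\mu\mathbf 1_{x<0}E}. \tag{4.2}$$
Since $\mu(w)=b/w^2+O(w^{-4})$ is analytic at infinity, $e^{\gamma E}=e^{i\phi\Sigma}+O(\log|w|/|w|)$ for large $w$. Near $x=0$, the function $\gamma-\frac{\mu(w)}{\pi i}\log x$ is holomorphic. Note also that conjugation $U\mapsto e^{i\phi\Sigma}Ue^{-i\phi\Sigma}$ represents the rotation $\mathcal R_\xi$.

Suppose $\xi>1$. Then $E(-\xi)$ has distinct real eigenvalues, so $\Phi^0=e^{\gamma E}e^{-i\phi\Sigma}$ is bounded on $\mathbb C_+$, as is its inverse. By (4.1) and (4.2),
$$\Phi^0\in I+L^2_+,\qquad \Phi^{0*}\Gamma^0\Phi^0=w+(\mathcal R_\xi u_+)\cdot\sigma,\qquad \Gamma^0\Phi^0\in\mathcal H_-. \tag{4.3}$$

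For $0\le\xi<1$, $\xi\ne a$, we set
$$Z=\Big(\frac{w+1}x\Big)^{1/2}e^{\gamma E}\operatorname{diag}\Big(\frac\lambda{w+1},1\Big),\qquad \Omega=\operatorname{diag}(\lambda^2,w^2-1),$$
with the square root tending to $1$ at infinity.

**Lemma 4.1.**

*(a) $Z$ extends holomorphically across $\mathbb R\setminus\{0\}$. It satisfies $\det Z=\lambda/x$ and $Z^*\Gamma^0Z=\Omega/x$.*

*(b) Near $0$, $Z=M(x)\,x^{-1/2-i\Lambda(x)}$, with $M$ and $\Lambda(\cdot)$ holomorphic and $M$ invertible. The matrix*
$$\Lambda:=\Lambda(0)=\frac{\mu(\xi)}\pi\begin{pmatrix}-b\xi&-a\lambda\\a\lambda&b\xi\end{pmatrix}$$
*has eigenvectors $v_1=(-q,1)$ and $v_2=(1,-q)$, with eigenvalues $\nu$ and $-\nu$.*

*(c) For $p\in\mathbb C^2$ and $|\zeta|=1$, put $p'=e^{-i\phi\Sigma}p$ and*
$$f_{\zeta,p}=Z\,(xp_1'/\lambda+\zeta p_2',\ p_2').$$
*Then $f_{\zeta,p}\in\mathcal H_+$, $\Gamma^0f_{\zeta,p}\in\mathcal H_-$, $f_{\zeta,p}-p$ is square integrable near infinity, and*
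$$\langle\Gamma^0f_{\zeta,p},f_{\zeta,p}\rangle=\langle(w+Q_\xi(\zeta)\cdot\sigma)p,p\rangle. \tag{4.4}$$

*Proof.* (a) The identities follow from $\operatorname{tr}E=0$, (4.1) and (4.2), since $(w+1)/x<0$ exactly for $-1<w<-\xi$. By reflection, only the point $w=-1$ needs attention. There $\mu+\frac1{2r}\log|w+1|$ is analytic, so $\gamma+\frac1{2r}\log(w+1)$ is holomorphic. Hence $(w+1)^{1/2}e^{\gamma E}$ is a holomorphic matrix times
$$\frac{r+E}{2r}+(w+1)\frac{r-E}{2r}.$$
The first column of this matrix vanishes at $w=-1$, which cancels the pole in $Z$.

(b) Use the behavior of $\gamma$ at $x=0$, and conjugate $E$ by $\operatorname{diag}(\lambda/(w+1),1)$. The eigenvectors are checked using $b^2\xi^2-r^2=a^2\lambda^2$.

(c) The number $\nu$ is real for $\xi>a$. For $\xi<a$, it equals $\frac i\pi\arctan(|r|/b)$. In both cases $|\operatorname{Im}\nu|<1/2$, so $Z\in\mathcal H_+$. Also $Z^{-1}/x=\operatorname{adj}Z/\lambda\in\mathcal H_+$, and so $\Gamma^0Z=(Z^{-1}/x)^*\Omega\in\mathcal H_-$. The behavior at infinity follows from that of $e^{\gamma E}$. Finally, the left side of (4.4) is
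$$\frac{|xp_1'+\lambda\zeta p_2'|^2+(w^2-1)|p_2'|^2}{x}=w|p|^2+\xi(|p_1'|^2-|p_2'|^2)+2\lambda\operatorname{Re}(\zeta p_2'\overline{p_1'}),$$
which is the right side. ∎

All these objects depend continuously on $\xi$, with locally uniform bounds.

If $\xi<a$, part (b) gives $|Zv_1|+|xZ|\lesssim|x|^{-1/2+|\nu|}+|x|^{1/2-|\nu|}$ near $0$. Therefore
$$f_{-q,p}\in p+L^2_+\qquad(0\le\xi<a). \tag{4.5}$$

If $a<\xi<1$, put $Z_0=M(0)\,x^{-1/2-i\Lambda}$. Then $|Z_0^{\pm1}|\lesssim|x|^{\mp1/2}$, and $Z-Z_0=o(|x|^{-1/2})$ at $0$. Moreover,
$$Z_0^*(V^0-\xi)Z_0=\lambda^2\sigma_3/x. \tag{4.6}$$
Indeed, on each half-line, $x$ times the left side is a trigonometric polynomial in $\log|x|$. By (a) it tends to $\lambda^2\sigma_3$ as $x\to0$, so it is constant.

### 4.2 The spectrum of the Lax operator

We have $T_{U_0}^2=I-H_{U_0}^*H_{U_0}$. The function $U_0$ differs from $\frac12(U_++U_-)+b\Sigma\tanh x$ by a continuous function vanishing at infinity. The Hankel operator of such a function is compact [15]. So $H_{U_0}$ has essential norm at most $b$, and the spectrum of $T_{U_0}$ in $(-a,a)$ is discrete.

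For $a<\xi<1$, let $\beta=\epsilon/2$ and
$$\mathcal V_\xi=\{\varphi\in\mathcal H_+\cap L^{2,-\beta}:\ (U_0-\xi)\varphi\in\mathcal H_-\},\qquad k(\varphi)=\frac{\sigma_3}{2\pi i\lambda^2}\int Z_0^*\Delta\varphi\,dx.$$
The integral converges by the Cauchy–Schwarz inequality.

**Lemma 4.2.** *For $\varphi\in\mathcal V_\xi$,*
$$\|\varphi-Z_0k(\varphi)\|_{L^{2,\beta}}\lesssim\|\Delta\varphi\|_{L^{2,\beta}}<\infty. \tag{4.7}$$
*The kernel of $k$ is $\ker(T_{U_0}-\xi)$. Its range is contained in a line $\mathbb C(v_1+e^{i\delta(\xi)}v_2)$, with $\delta(\xi)$ real. The eigenvalues of $T_{U_0}$ do not accumulate in $(a,1)$.*

*Proof.* Put $\psi=Z_0^*\Delta\varphi$. By (4.6),
$$Z_0^*(U_0-\xi)\varphi=\lambda^2\sigma_3x^{-1}Z_0^{-1}\varphi+\psi.$$
The left side is in $\mathcal H_-$, the first term on the right is in $\mathcal H_+$, and all terms lie in $L^{2,1/2-\beta}$. Hence $\lambda^2\sigma_3x^{-1}Z_0^{-1}\varphi=-\Pi\psi$. We now use
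$$x\,\Pi\psi=\Pi(x\psi)-\frac1{2\pi i}\int\psi. \tag{4.8}$$
This gives $\varphi=Z_0k(\varphi)-\lambda^{-2}Z_0\sigma_3\Pi(x\psi)$. The boundedness of $\Pi$ on $L^{2,\beta-1/2}$ yields (4.7).

Let $\varphi,\tilde\varphi\in\mathcal V_\xi$. The function $\langle(U_0-\xi)\varphi,\tilde\varphi\rangle$ belongs to $\mathcal H_+\cap\mathcal H_-$ and to $L^1(|x|^{-2\beta}dx)$, so it vanishes. By (4.6) and (4.7), on $x>1$ it equals $\lambda^2\langle\sigma_3k(\varphi),k(\tilde\varphi)\rangle/x$ plus an integrable function. So the range of $k$ is isotropic for $\sigma_3$. The isotropic lines are exactly the lines $\mathbb C(v_1+e^{i\delta}v_2)$ with $\delta$ real.

If $k(\varphi)=0$, then $\varphi\in L^{2,\beta}\cap L^{2,-\beta}\subset L^2$, so $T_{U_0}\varphi=\xi\varphi$. Conversely, an eigenfunction satisfies $\varphi=(U_0-\xi)^{-1}H_{U_0}\varphi\in H^{s'}$, so it lies in $\mathcal V_\xi$. Then $k(\varphi)=0$ by (4.7), because $|x|^{-1/2}$ is not square integrable at infinity.

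Finally, normalized eigenfunctions with eigenvalues in a compact subset of $(a,1)$ are bounded in $H^{s'}\cap L^{2,\beta}$. They are thus precompact in $L^2$, and cannot contain an infinite orthonormal family. ∎

This proves the first assertion of Theorem 1.3. We shall see that $k\not\equiv0$ for $\xi\notin\mathcal E$, so that $\delta(\xi)$ is uniquely defined.

### 4.3 Rays outside the bands

Let $t_n\to\infty$ and $\xi_n\to\xi\notin\mathcal E$. We extract subsequences freely. Put
$$V_n=U_0(t_nx),\qquad \Gamma_n=x-\xi_n+V_n,\qquad W_n=U(t_n,\xi_nt_n).$$
By scaling, $W_n$ is the value at $(1,\xi_n)$ of the solution with datum $V_n$. Let $\Phi_n$ be the corresponding matrix in Proposition 3.2. For $p_n\in\mathbb C^2$, the function $f_n=\Phi_np_n$ satisfies
$$f_n\in p_n+L^2_+,\qquad \Gamma_nf_n\in\mathcal H_-,\qquad \langle\Gamma_nf_n,f_n\rangle=\langle(x-\xi_n+W_n)p_n,p_n\rangle. \tag{4.9}$$

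**Lemma 4.3.** *If $|p_n|+\|\langle x\rangle^{-2}f_n\|_{L^1}$ is bounded, then $f_n-p_n$ is precompact in $L^2(|x|>\rho)$ for every $\rho>0$.*

*Proof.* Take $\chi\in C_c^\infty(-\rho,\rho)$ equal to $1$ for $|x|\le\rho/2$. By (1.2), there are uniformly Lipschitz sphere-valued maps $\tilde V_n$ equal to $V_n$ for $|x|\ge\rho/2$. Let $\tilde\Gamma_n,\tilde\Phi_n$ be the associated objects, and set
$$\tilde f_n=f_n-\Pi(\chi f_n)=(1-\chi)f_n+\Pi_-(\chi f_n).$$
Then $\tilde\Gamma_n\tilde f_n=(1-\chi)\Gamma_nf_n+\tilde\Gamma_n\Pi_-(\chi f_n)$. Modulo $\mathcal H_-$, this equals
$$g_n=-\Pi(\chi\Gamma_nf_n)+\Pi\big(\tilde V_n\Pi_-(\chi f_n)\big),$$
which is bounded in $Y$ by Lemma 2.1. So $\tilde f_n-\tilde\Phi_np_n$ solves (2.3) for $\tilde V_n$, with right side $g_n$. By Proposition 2.5, this sequence and $\tilde\Phi_n-I$ are precompact in $L^2$. By Lemma 2.1, so is $\Pi_-(\chi f_n)$. ∎

*Proof of Theorem 1.3, parts 1 and 2.* Here $\xi$ is outside the spectrum of $T_{U_0}$. Each $T_{V_n}$ is unitarily equivalent to $T_{U_0}$ by dilation.

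We claim that $\|f_n-p_n\|_2\lesssim|p_n|$. Otherwise, we may assume $\|f_n-p_n\|_2=1$ and $p_n\to0$. A weak limit $f$ of $f_n-p_n$ satisfies $f\in L^2_+$ and $\Gamma^0f\in\mathcal H_-$, so $f=0$ by Lemma 2.4. By Lemma 4.3, $f_n-p_n\to0$ in $L^2(|x|>\rho)$ for every $\rho$. In particular $x\chi f_n\to0$ in $L^2$, where $\chi\in C_c^\infty$ equals $1$ near $0$. By Lemma 2.1,
$$(T_{V_n}-\xi_n)\Pi(\chi f_n)=\Pi(\chi\Gamma_nf_n)-\Pi(x\chi f_n)-\Pi\big(V_n\Pi_-(\chi f_n)\big)\to0\quad\text{in }L^2.$$
Hence $\Pi(\chi f_n)\to0$, and then $\chi f_n\to0$. This is a contradiction.

Now fix $p_n=p$. By the claim and Lemma 4.3, $f_n$ converges in $L^2_{\rm loc}(\mathbb R\setminus\{0\})$ to some $f\in p+L^2_+$ with $\Gamma^0f\in\mathcal H_-$. By Lemma 2.4 there is only one such $f$. It is $\Phi^0p$ if $\xi>1$, by (4.3), and $f_{-q,p}$ if $\xi<a$, by (4.5). Passing to the limit in (4.9) and using (4.3) or (4.4), we obtain the limit of $\langle W_np,p\rangle$ for every $p$. As the sequences $t_n,\xi_n$ were arbitrary, the convergence is locally uniform. ∎

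### 4.4 Rays inside the band

Let $a<\xi<1$, $\xi\notin\mathcal E$. An index $n$ on $Z,\Omega,\Lambda$ means that they are computed at $\xi_n$. Fix a small interval $J=(-\rho,\rho)$ such that Lemma 4.1(b) holds near $\bar J$ and $\Omega$ is invertible on $\bar J$. Put
$$\varphi_n(x)=t_n^{-1/2}f_n(x/t_n),\qquad \mathcal N_n=|p_n|+\|\langle x\rangle^{-2}f_n\|_{L^1}+\|\varphi_n\|_{L^{2,-\beta}(t_nJ)}.$$
This is finite, because $\Gamma_n$ is invertible on $\bar J$ and $\Gamma_nf_n$ is locally bounded.

In Steps 1–4 we assume that $\mathcal N_n$ is bounded. We may assume that $p_n\to p$ and that the angles
$$\theta_n=2\nu(\xi_n)\log t_n+\delta(\xi)$$
converge modulo $2\pi$ to some $\theta$. We may also assume that $t_n^{i\Lambda_n}$ converges.

**Step 1: the limit in the core.** The functions
$$\varphi_n\in\mathcal H_+,\qquad G_n=(U_0-\xi_n+x/t_n)\varphi_n\in\mathcal H_-$$
are bounded in $\langle x\rangle^3L^1$ and in $L^2_{\rm loc}$. For $\chi\in C_c^\infty$ and large $n$, we can write $\chi\varphi_n=B_n\chi G_n$ with $B_n$ bounded in $W^{1,\infty}$. Thus
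$$\chi\varphi_n=\Pi_-(\chi\varphi_n)+\Pi B_n\Pi(\chi G_n)+\Pi B_n\Pi_-(\chi G_n).$$
By Lemmas 2.1 and 2.2, this is bounded in $H^{s'}$. So $\varphi_n\to\varphi$ locally uniformly, and $\varphi\in\mathcal V_\xi$.

**Step 2: an exact representation.** Write
$$\psi_n=Z_n^*\,\Delta(t_nx)f_n=\psi_n'+\psi_n'',\qquad \psi_n'=\psi_n\mathbf 1_J.$$
By Lemma 4.3 and the decay of $\Delta$, $\psi_n''\to0$ in $L^2+L^{2/\epsilon}$. Since $|Z_n|\lesssim|x|^{-1/2}$ on $J$ and $2\beta=\epsilon$, a change of variables gives
$$\|\psi_n'\|_{L^1}\lesssim1,\qquad \|x\psi_n'\|_{L^{2,\beta-1/2}}\lesssim t_n^{-\beta},\qquad \|\psi_n'\|_{L^{2,1/2-\beta}}\lesssim t_n^\beta\|\Delta\varphi_n\|_{L^{2,-\beta}(t_nJ)}. \tag{4.10}$$
By Lemma 4.1(a),
$$Z_n^*\Gamma_nf_n=x^{-1}\Omega_nZ_n^{-1}f_n+\psi_n.$$
The left side is in $\mathcal H_-$ and the first term on the right is in $\mathcal H_+$. Hence
$$x^{-1}\Omega_nZ_n^{-1}f_n=\ell_n-\Pi\psi_n \tag{4.11}$$
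for a polynomial $\ell_n$. Its degree is at most one, by the growth at infinity. Evaluating (4.11) at $x=i$ and $x=2i$ shows that its coefficients are bounded, because $f_n(i)$ and $f_n(2i)$ are controlled by $\|\langle x\rangle^{-2}f_n\|_{L^1}$.

**Step 3: the limit away from the core.** Let $\kappa_n=\frac1{2\pi i}\int\psi_n'$. We may assume $\ell_n\to\ell$ and $\kappa_n\to\kappa$. By (4.8), (4.10) and (4.11),
$$f_n-Z_n\Omega_n^{-1}(x\ell_n+\kappa_n)\to0\qquad\text{in }L^{2,\beta}(J)\subset L^1(J).$$
Together with Lemma 4.3, this shows that $f_n\to f$ in $\langle x\rangle^2L^1$ and in $L^2_{\rm loc}(\mathbb R\setminus\{0\})$. The limit $f$ belongs to $\mathcal H_+$, and $f-p\in L^2(|x|>\rho)$.

Put $h=Z^{-1}f$. The identity $\Omega h=x\ell+\kappa$ holds on $J$, hence on $\mathbb R$, since both sides are in $\mathcal H_+$. The function $h$ is square integrable near $w=\pm1$, so it is a polynomial. The behavior of $f$ at infinity gives
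$$h=(xp_1'/\lambda+h_1(0),\ p_2'),\qquad h(0)=\lambda^{-2}\sigma_3\kappa. \tag{4.12}$$

**Step 4: matching.** We have
$$2\pi i\,\kappa_n=\int_{t_nJ}t_n^{-1/2}Z_n(x/t_n)^*\,\Delta(x)\varphi_n(x)\,dx.$$
The matrix $t_n^{-1/2}Z_n(x/t_n)$ is $O(|x|^{-1/2})$. For fixed $x\neq0$ it equals $Z_0(x)\,t_n^{i\Lambda_n}+o(1)$. The region $|x|>R$ contributes $O(R^{-\beta})$, uniformly in $n$. Using Step 1 and $\Lambda_n^*=\sigma_3\Lambda_n\sigma_3$, we obtain
$$h(0)=\lim_{n\to\infty}t_n^{-i\Lambda_n}k(\varphi). \tag{4.13}$$
By Lemmas 4.1(b) and 4.2, $h(0)$ is a multiple of
$$v_1+e^{i\theta}v_2=(e^{i\theta}-q,\ 1-qe^{i\theta}).$$
So (4.12) becomes
$$f=f_{\zeta,p},\qquad \zeta=\frac{e^{i\theta}-q}{1-qe^{i\theta}}. \tag{4.14}$$

**Step 5: the a priori bound.** We claim that $\mathcal N_n\lesssim|p_n|$. Otherwise, we may assume $\mathcal N_n=1$ and $p_n\to0$. By (4.14), $f=0$, so the first two terms of $\mathcal N_n$ tend to zero. By (4.13), $k(\varphi)=0$. Since $\xi$ is not an eigenvalue, Lemma 4.2 gives $\varphi=0$.

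On $J$, (4.11) gives $|f_n|\lesssim|x|^{1/2}|\ell_n-\Pi\psi_n|$. By (4.10),
$$\|\varphi_n\|_{L^{2,-\beta}(t_nJ)}=t_n^{-\beta}\|f_n\|_{L^{2,-\beta}(J)}\lesssim t_n^{-\beta}+\|\Delta\varphi_n\|_{L^{2,-\beta}(t_nJ)}.$$
The right side tends to zero, because $\varphi_n\to0$ locally uniformly and $\Delta$ vanishes at infinity. This contradicts $\mathcal N_n=1$.

*Proof of Theorem 1.3, part 3.* Fix $p_n=p$. By Step 5, Steps 1–4 apply. Passing to the limit in (4.9) and using (4.14) and (4.4), we obtain $W_n\to Q_\xi(\zeta)\cdot\sigma$. Choosing $p$ with $p_2'\ne0$ in (4.12) and (4.13) also shows that $k\not\equiv0$.

We have thus proved that, for all sequences $t_n\to\infty$ and $\xi_n\to\xi$,
$$u(t_n,\xi_nt_n)-Q_{\xi_n}\Big(\frac{e^{i\theta_n}-q(\xi_n)}{1-q(\xi_n)e^{i\theta_n}}\Big)\to0. \tag{4.15}$$
Constant sequences $\xi_n$ give the pointwise asymptotics, since $2\nu=\frac1\pi\log\frac{b+r}{b-r}$.

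Given $\xi_n\to\xi$, choose $t_n\ge n$ so large that the pointwise asymptotics at $\xi_n$ holds with error at most $1/n$. Comparison with (4.15) gives $\delta(\xi_n)\to\delta(\xi)$ modulo $2\pi$. So $\delta$ is continuous, and (4.15) yields locally uniform convergence. ∎

*Proof of Corollary 1.4.* We have $u_\varepsilon(t,x)=u(t/\varepsilon,x/\varepsilon)$, so Theorem 1.3 applies at time $t/\varepsilon$ for almost every $\xi$. Expand
$$\frac{e^{i\theta}-q}{1-qe^{i\theta}}=-q+(1-q^2)\sum_{j\ge1}q^{j-1}e^{ij\theta}.$$
Since $\nu'>0$ on $(a,1)$, the Riemann–Lebesgue lemma shows that each term with $j\ge1$ tends weakly to zero. This gives the weak limit. Convergence in measure would force the limit to have length one. ∎

Theorem 1.3 gives no rate of convergence, and it says nothing about the rays $\xi\in\mathcal E$. By analogy with [9], one expects the eigenvalues of $T_{U_0}$ to produce solitary waves along these rays. We do not prove this, and we do not describe the transition regions at $\xi=a$ and $\xi=1$.
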